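\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tF}{\widetilde F}
\newcommand{\tZ}{\widetilde Z}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Four-manifolds without small minimal surfaces]{Volume and diameter do not bound the smallest area of a minimal surface in dimension four}
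\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed Riemannian 4-manifolds of arbitrarily small volume and diameter in which every nonzero stationary integral 2-varifold has area at least one. Thus the curvature-free bounds of Nabutovsky and Rotman for stationary 1-cycles have no analogue for minimal surfaces in dimension four. The examples are built from random hyperbolic 3-manifolds with geodesic boundary, glued from L\"obell polyhedra.
\end{abstract}
\maketitle

\section{Introduction}

For a closed Riemannian manifold $M$, let $A(M)$ be the least mass of a nonzero stationary integral 2-varifold in $M$. Our main result is the following.

\begin{theorem}\label{main}
For every $\ep>0$ there is a closed connected oriented smooth Riemannian 4-manifold $M$ with
$$\vol(M)\le\ep,\qquad \diam(M)\le\ep,\qquad A(M)\ge1 .$$
\end{theorem}

In particular, no inequality $A(M)\le C\vol(M)^{1/2}$ holds in dimension four. The lower bound applies to every closed minimal surface in $M$, whether embedded, immersed or branched, and whatever its genus, index or homology class.

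By the min-max theory of F.~Almgren and J.~Pitts \cite{Pi}, a closed Riemannian manifold contains stationary integral varifolds of every intermediate dimension. M.~Gromov \cite{Gr} asked whether volume controls the length of a shortest closed geodesic. A.~Nabutovsky and R.~Rotman \cite{NR1} proved the corresponding statement for stationary 1-cycles: their least mass is bounded by the volume alone, and also by the diameter alone. The question whether the volume bound extends to minimal surfaces is raised in \cite[Section 1.2]{GL}; see also the introduction of \cite{WZ}.

The known upper bounds use further data. Nabutovsky and Rotman \cite{NR2} use homological filling functions. P.~Glynn-Adey and Ye.~Liokumovich \cite{GL} and S.~Sabourau \cite{Sa} treat hypersurfaces under a lower Ricci bound. For surfaces in 4-manifolds, N.~Wu and Z.~Zhu \cite{WZ} bound $A(M)$ in terms of volume and diameter when $|Ric|\le3$ and $H_1(M)=0$.

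In the opposite direction, M.~Fr\k{a}czyk and B.~Lowe \cite{FL} showed that stationary integral varifolds have mass comparable to the ambient volume in two settings: codimension at most two in octonionic hyperbolic 16-manifolds, and small codimension in split locally symmetric spaces of large rank. These results do not reach surfaces. In dimension four, M.~Freedman \cite{Fr} made the mod 2 systole large compared with $\vol^{1/2}$, which bounds from below the areas of homologically nontrivial surfaces. Theorem~\ref{main} removes the homological restriction. Like Freedman, we multiply a 3-manifold with large surfaces and long loops by a long circle.

\begin{theorem}\label{thm1}
There are constants $c,C>0$ with the following property. For every large $T$ and every sufficiently large $n$ divisible by $4$, there are a closed connected oriented Riemannian 3-manifold $(X,g)$ and a smooth function $u>0$ on $X$ such that the warped product
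$$M=X\times\R/(nT^{-2}\Z),\qquad G=g+u^2dz^2,$$
satisfies:
\begin{enumerate}
\item $A(X,g)\ge cn$.
\item Every stationary integral 2-varifold in $M$ whose support meets all slices $X\times\{z\}$ has mass at least $cn$.
\item $\vol(M)\le Cn^2\,T^{-1}\log T$ and $\diam(M)\le C\log n$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{thm1} implies Theorem~\ref{main}. Suppose a stationary integral 2-varifold misses a slice. Then $z\partial_z$ is defined near its support, and the divergence of this field along a plane $P$ is the squared length of the projection of $u^{-1}\partial_z$ to $P$. So almost all tangent planes are tangent to slices, and the varifold projects to a stationary integral varifold in $X$ of the same mass. Hence (1) and (2) give $A(M)\ge cn$. Now divide the metric by $cn$, and take first $T$ and then $n$ large.
\end{remark}

\begin{remark}
The topology of our examples depends on $\ep$, and their first Betti number is positive. We do not decide whether there are simply connected examples, or examples for surfaces in dimension five and higher.
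\end{remark}

Here is an outline of the proof. We glue $4n$ copies of a right-angled polyhedron at random to get a hyperbolic manifold $F$ with geodesic boundary. The faces being glued are arranged in a long cycle. If one ignores a short stretch of this cycle, the remaining gluings are almost independent, so small subsets of $F$ that avoid the stretch are close to forests. It follows that a small subset of $F$ cannot branch at all of its points.

We close $F$ up by long shrinking collars and tiny handlebodies. A barrier argument shows that the support of a stationary 2-varifold branches everywhere, and this gives (1). For (2), we let the circle grow along the collars at the rate at which their cross-sections shrink. Since $F$ has few short loops, a second barrier forces a varifold that travels along the circle to spread out in $X$. It then has area at least $cT^2$ per unit of $z$, while the collars increase the volume only by a factor $T\log T$.

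Our estimate for short loops adapts to this 3-dimensional model the character method that M.~Magee and D.~Puder \cite{MP} developed for surface groups; see also E.~Cassidy \cite{Ca}. A different model of random 3-manifolds with boundary was studied by B.~Petri and J.~Raimbault \cite{PR}.

\section{Preliminaries}

\subsection{Stationary varifolds}
We use two standard facts. The first is a form of the maximum principle of B.~White \cite{Wh}.

\begin{lemma}\label{max}
Let $Z$ be the support of a stationary 2-varifold and let $\varphi$ be smooth. If $\varphi|_Z$ has a local maximum at $q$, then $\tr_P\Hess\varphi\le0$ for some 2-plane $P\subset\ker d\varphi_q$.
\end{lemma}

\begin{proof}
Assume $\varphi(q)=0$, and make the maximum strict by subtracting $d(q,\cdot)^4$. If $\tr_P\Hess\varphi>0$ for all planes at $q$, the field $(\varphi+\eta)_+^2\nabla\varphi$, localized near $q$, contradicts stationarity for small $\eta>0$. So some plane has nonpositive trace. Apply this to $\varphi+K\varphi^2$ and let $K\to\infty$.
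\end{proof}

\begin{lemma}\label{mono}
There is $c_0>0$ with the following property. Let $G_0$ have nonpositive curvature on a ball $B(q,s)$, with injectivity radius at least $s$ at $q$. Suppose $G=G_0$ at $q$ and $|\nabla^{G_0}G|\le c_0/s$. Then a $G$-stationary integral 2-varifold whose support contains $q$ has mass at least $c_0s^2$ in the ball.
\end{lemma}

\begin{proof}
The $G_0$-distance $r$ from $q$ satisfies $\tr_P\Hess_G(r^2/2)\ge2-Cr/s$ and $|dr|^2_G\le1+Cr/s$. The usual proof of the monotonicity formula \cite{Si} applies.
\end{proof}

\subsection{Random gluings of L\"obell polyhedra}
Fix a large even integer $m$. Constants $c,C$ may depend on $m$ unless they are called absolute.

The L\"obell polyhedron $\Delta\subset\HH^3$ is compact and right-angled. It has a top face, a bottom face, and pentagonal side faces $\sigma_i$, $i\in\Z/m$. The face $\sigma_i$ meets $\sigma_{i\pm1}$ and $\sigma_{i\pm2}$. It also meets the top if $i$ is even and the bottom if $i$ is odd. With $\theta=2\pi/m$, the outer unit normals in $\R^{3,1}$ are
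$$(\alpha\cos i\theta,\ \alpha\sin i\theta,\ (-1)^i\beta,\ \gamma)\quad\text{and}\quad(0,0,\pm\gamma,\beta)/\sqrt{\gamma^2-\beta^2},$$
where $\alpha^2(1-\cos2\theta)=1$, $2\beta^2=\alpha^2(\cos\theta-\cos2\theta)$ and $\gamma^2=\alpha^2\cos2\theta+\beta^2$. As $m\to\infty$ we have $\beta^2\to3/8$ and $\gamma\asymp m$. The top and bottom are at distance $2\operatorname{artanh}(\beta/\gamma)\asymp1/m$, and the planes of any other two nonadjacent faces are separated by an absolute constant.

Let $W$ be generated by the reflections $s_i$ in the side faces. Then $\tF=W\Delta$ is convex and is bounded by disjoint planes. A ball whose diameter is less than the distance between any two nonadjacent faces of a right-angled polyhedron meets only mutually orthogonal mirrors of its reflection group. So, with absolute constants:
\begin{enumerate}
\item[(L1)] $\diam\Delta\le C\log m$;
\item[(L2)] distinct boundary planes of $\tF$ are at distance at least $c/m$;
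\item[(L3)] a segment of length $s$ meets at most $C(s+1)$ mirrors of $W$.
\end{enumerate}

Let $4\mid n$ and let $\rho\in A_n$ be an involution of $[n]=\{1,\dots,n\}$ without fixed points. For $e=(e_0,e_1)\in\Z_2^2$ we read the index of $e_i$ modulo $2$. Choose $\phi_1,\dots,\phi_m\in A_n$ uniformly at random subject to the four relations
\begin{equation}\label{rel}
r_e:=(\phi_m\rho^{e_{m+1}})\cdots(\phi_2\rho^{e_3})(\phi_1\rho^{e_2})=1,\qquad e\in\Z_2^2 .
\end{equation}
Take $m$ copies $\Omega_i$ of $\Z_2^2\times[n]$. By \eqref{rel}, the bijections
$$\Omega_i\to\Omega_{i+1},\qquad(e,x)\mapsto(e,\phi_i\rho^{e_{i+1}}x),$$
identify them all with one set $\Omega$. On $\Omega_i$, let $s_{i-1}$ and $s_i$ flip $e_{i-1}$ and $e_i$ respectively, and let $s_{i+1}$ flip $e_{i+1}$ and apply $\rho$. These rules agree under the identifications. They define an action of $W$ on $\Omega$ in which every $\langle s_{i-1},s_i,s_{i+1}\rangle\cong\Z_2^3$ acts freely. Therefore
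$$F=W\backslash(\tF\times\Omega)$$
is a compact hyperbolic 3-manifold with geodesic boundary, made of $4n$ copies of $\Delta$, which we call \emph{tiles}. It is oriented by the parity of $e_0+e_1$. We do not need it to be connected.

The vertices $v_i=\sigma_{i-1}\cap\sigma_i\cap\sigma_{i+1}$ and the edges $\sigma_i\cap\sigma_{i+1}$ form a closed zigzag in $\Delta$. Its copies form a graph $\Gg\subset F$. The vertices of type $i$ in $\Gg$ are the $\rho$-orbits in the $i$th copy of $[n]$. The edges of type $i$ are the triples $(i,x,y)$ with $\phi_i(x)=y$; such an edge joins the orbit of $x$ to the orbit of $y$.

\begin{lemma}\label{mix}
Let $\ell=1800$, and let the $\phi_i$ be independent and uniform. For an interval $I$ of indices, let $p_I$ be the density on $A_n^4$, with respect to the uniform probability, of the ordered product $(\prod_{i\in I}\phi_i\rho^{e_{i+1}})_e$. As $n\to\infty$, we have $\|p_I-1\|_2\to0$ if $|I|\ge\ell$, and $\|p_I-1\|_\infty\to0$ if $|I|\ge2\ell$.

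Consequently, under \eqref{rel}, the permutations outside any $2\ell$ consecutive indices have density $1+o(1)$ with respect to independent uniform ones.
\end{lemma}

\begin{proof}
We use that the irreducible characters of $A_n$ satisfy $\sum_\chi\chi(1)^{-1}\to1$ \cite{LiS} and $|\chi(\rho)|\le\chi(1)^{2/3}$ for large $n$ \cite{LaS}.

Let $V=V_1\otimes\dots\otimes V_4$ be a nontrivial irreducible representation of $A_n^4$, where $V_1$ has the largest dimension $d$. The Fourier transform of one factor of the product is $P_0R$. Here $P_0$ projects onto the invariants of the diagonal $A_n$, and $R$ applies $\rho$ to two of the four tensor factors. On invariants, this pair may be replaced by the complementary pair. So we may assume that the two pairs, which alternate with the parity of $i$, are $\{1,2\}$ and $\{1,3\}$. Between two copies of $P_0$, we may replace $R$ by its average $C_{12}$ or $C_{13}$ under diagonal conjugation. These averages commute with $P_0$. Three consecutive factors therefore have norm at most $\|C_{12}C_{13}\|$.

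Put $k=d^{1/20}$. Let $P_{1j}$ project onto the sum of the irreducible constituents of $V_1\otimes V_j$ of dimension at most $k$. On its kernel, $\|C_{1j}\|\le k^{-1/3}$. A constituent $U$ has multiplicity $\dim\operatorname{Hom}_{A_n}(V_1,U\otimes V_j^*)\le\dim U$, so $P_{1j}$ has rank at most $2k^3$. By Schur's lemma its partial trace over $V_j$ is a scalar, namely its rank divided by $d$. Thus on $V_1\otimes V_2\otimes V_3$,
$$\|P_{12}P_{13}\|^2\le\tr(P_{12}P_{13})\le4k^6/d .$$
It follows that $\|C_{12}C_{13}\|\le d^{-1/100}$ for large $n$, and that $\|\hat p_I(V)\|\le d^{-6}$. The contribution of $V$ to $\|p_I-1\|_2^2$ is at most $(\dim V)^2d^{-12}\le1/\dim V$, and the sum of these terms tends to zero. Convolving two such densities gives the uniform estimate. The last statement follows by Bayes' formula, since \eqref{rel} is unchanged by cyclic rotation of the factors.
\end{proof}

\subsection{Short loops and small subgraphs}
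Let $\Gamma$ be the kernel of the action of $W$ on $\Z_2^2$. For $J\le\Gamma$, let $\fix_J$ be the number of points of $\{0\}\times[n]\subset\Omega_1$ fixed by $J$.

\begin{lemma}\label{fix}
Let $J\le\Gamma$ be finitely generated. Then $\E\fix_J=O(1)$ if $J$ is nontrivial, and $\E\fix_J=O(1/n)$ if $J$ is not cyclic.
\end{lemma}

\begin{proof}
Write $\rho_i$ for $\rho$ acting on the $i$th copy of $[n]$. The rules defining the action express each $\gamma\in\Gamma$, acting on $\{0\}\times[n]$, as a word in the $\phi_i^{\pm1}$ and $\rho_i$. The substitution
\begin{equation}\label{subs}
\phi_i\mapsto1,\qquad\rho_i\mapsto s_{i-1}s_{i+1}
\end{equation}
sends this word to $\gamma$ and sends each $r_e$ to $1$. To see this, write $(e,x)\in\Omega_i$ as $s_{i-1}^{e_{i-1}}s_i^{e_i}(0,x)$; under \eqref{subs}, each rule and each identification becomes an identity in $W$.

\emph{Step 1: large representations.} Fix words for the generators of $J$. Listing the points visited by these words writes $\fix_J$ as a sum of at most $n^s$ indicators, with $s$ independent of $n$. Each indicator is a product of conditions $\phi_i(x)=y$. We use independent $\phi_i$ and expand the indicator of \eqref{rel} in characters. By Lemma~\ref{mix},
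$$\E\fix_J=(1+o(1))\,\E_{\rm ind}\Big[\fix_J\prod_e\sum_\chi\chi(1)\chi(r_e)\Big].$$
Fix one indicator and split the indices into three intervals of length at least $\ell$. We get a convolution of three nonnegative densities, each dominated by some $p_I$ and hence of $L^2$ norm at most $2$. By Plancherel's formula, the Fourier transform of the third at $V$ has norm at most $2(\dim V)^{-1/2}$. Cauchy--Schwarz for the other two shows that all $V$ with $\dim V\ge d$ together contribute at most $8d^{-1/2}$.

For fixed $k$, an irreducible representation of $A_n$ not given by a partition $\lambda$ with $\lambda_1\ge n-k$ has dimension at least $c_kn^{k+1}$ \cite{Ra}. Take $k=2s+2$. It remains to estimate, for fixed $j_e\ge0$,
\begin{equation}\label{low}
\E_{\rm ind}\Big[\fix_J\prod_eK_{j_e}(r_e)\Big],\qquad K_j=\sum_{\lambda_1=n-j}\chi_\lambda(1)\chi_\lambda .
\end{equation}

\emph{Step 2: the kernels $K_j$.} Consider functions on $[n]^j$ supported on injective tuples. By Pieri's rule, the constituents with $\lambda_1=n-j$ form the $S_n\times S_j$-module
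$$H_j=\bigoplus_{\nu\vdash j}V_{(n-j,\nu)}\otimes V_\nu .$$
These constituents do not occur among functions on $[n]^{j-1}$, so each element of $H_j$ has sum zero in each variable. Let $P_j$ be the orthogonal projection onto $H_j$, and put $\vartheta(\pi)=\tr(\pi P_j)$ for $\pi\in S_j$. Expanding the Jacobi--Trudi determinant along its first row gives
$$\dim V_{(n-j,\nu)}=\sum_l(-1)^l\binom n{j-l}\dim V_{\nu/1^l},\quad\text{so}\quad\vartheta=\sum_l(-1)^l\binom n{j-l}\operatorname{Ind}_{S_l}^{S_j}\operatorname{sgn}.$$
Hence $\vartheta(\pi)=O(n^{\fix\pi})$.

Let $d_H$ be the Hamming distance. We claim that $P_j(I,I')=O(n^{-d_H(I,I')})$ for injective tuples $I,I'$. If $I'=\pi I$, the entry is $\vartheta(\pi)/(n)_j$, where $(n)_j$ is the falling factorial. Otherwise, take an entry of $I'$ that does not occur in $I$ and sum over its values. The sum is zero. At least $n-2j$ of its terms equal $P_j(I,I')$. The other nonzero terms, at most $j$ in number, have fewer entries outside $I$ and Hamming distance at least $d_H(I,I')-1$. The claim follows by induction.

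Therefore the matrix $Q_j=\frac1{j!}\sum_\pi\vartheta(\pi)\pi P_j$ satisfies
$$K_j(g)=\tr(Q_jg),\qquad Q_j(I,I')=O(n^{\,j-d_H(I,I')}).$$

\emph{Step 3: diagrams.} The space $H_j$ is invariant. So in $\tr(Q_jr_e)$ we may subtract $1/n$ from each entry of each permutation matrix $\phi_i$, and keep only injective tuples at every stage. Thus $K_j(r_e)$ is a sum over families of $j$ \emph{strands} $(x_1,\dots,x_{m+1})$ that are distinct in every position. A strand has weight
$$\prod_{i=1}^m\Big(\mathbf 1[\phi_i(\rho^{e_{i+1}}x_i)=x_{i+1}]-\frac1n\Big),$$
and is called \emph{closed} if $x_{m+1}=x_1$. The coefficient of a family with $k$ closed strands is $O(n^k)$.

Each term of \eqref{low} defines a graph. Its vertices are the $\rho_i$-orbits that occur, and its edges are the distinct triples $(i,x,y)$ that occur, in strands or in $\fix_J$. Suppose there are $V$ vertices and $E$ edges. There are $O(1)$ patterns of coincidences among the labels and their $\rho$-images, and $O(n^V)$ terms of each pattern.

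Call an edge $(i,x,y)$ \emph{isolated} if it occurs only once, in a strand, and no other edge of type $i$ has the same $x$ or the same $y$. If there are $U$ isolated edges, the expected product of the weights and indicators is $O(n^{-E-U/2})$; compare \cite{Bo}. Indeed, the factors belonging to any other edge multiply to $O(1)\mathbf 1[\phi_i(x)=y]+O(1/n)$. Expand these. If $a$ consistent indicators of type $i$ are kept and $b$ edges of type $i$ are isolated, the expectation over $\phi_i$ is $n^{-a-b}$ times a $b$th finite difference of $l\mapsto n^l/(n)_l$. The coefficient of $n^{-p}$ in this function is a polynomial of degree $2p$ in $l$, so the difference is $O(n^{-b/2})$.

For a component $Y$ with $k_Y$ closed strands, put $\chi_Y=V_Y-E_Y+k_Y$. The exponent of $n$ for the pattern is at most $\sum_Y(\chi_Y-U_Y/2)$.

\emph{Step 4: the exponent.} Strands with the same $e$ share no edge. Strands with different $e$ cannot share three consecutive edges, since these determine $e$. So if a strand passes through four consecutive vertices of degree two, with types in $\{2,\dots,m\}$, no other strand uses any of the three edges between them.

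Suppose that in a union of $k$ strands, no strand has four such vertices. Then each strand passes through at least $m/5$ vertices of degree at least three. At most $2d$ strands pass through a vertex of degree $d$, and $d/2-1\ge d/6$ for $d\ge3$. There are at most $2k$ vertices of degree one. So this union has
\begin{equation}\label{dense}
E-V\ge k(m/60-1)\ge2k .
\end{equation}

The substitution \eqref{subs} defines a homomorphism $\pi_1(Y)\to W$ that kills closed strands. As long as some closed strand has an edge lying on no other closed strand, delete this edge and forget the strand. This changes neither $\chi_Y$, nor connectedness, nor the image of $\pi_1(Y)$. If some closed strands remain, \eqref{dense} applies to their union and gives $\chi_Y\le-1$. If none remain, the image is generated by $1-\chi_Y$ elements. Thus $\chi_Y\le1$ always, $\chi_Y\le0$ if the image is nontrivial, and $\chi_Y\le-1$ if it is not cyclic.

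For the component carrying the words of $J$, the image contains $J$. Any other component is a union of strands. Either it has $U_Y\ge3$ or it satisfies \eqref{dense}, and in both cases $\chi_Y-U_Y/2\le0$. This proves the lemma.
\end{proof}

\begin{lemma}\label{good}
For every $\eta>0$ there are $\delta_0,K>0$ such that, for every $r$ and all large $n$, some manifold $F$ as above has the following properties.
\begin{enumerate}
\item A subgraph of $\Gg$ with $v\le\delta_0n$ vertices, whose edge types avoid some $2\ell$ consecutive indices, has first Betti number at most $2\eta v+K$.
\item The loops of length at most $r$ at any point generate a cyclic subgroup of the fundamental group. Outside at most $\sqrt n$ tiles this subgroup is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many subgroups of $\Gamma$ are relevant to (2). By Lemma~\ref{fix} and Markov's inequality, (2) holds with probability tending to one.

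For (1), we may assume $\eta<1$, and by Lemma~\ref{mix} we may take the permutations independent. The expected number of subgraphs with $v$ vertices and $k=\lceil(1+\eta)v\rceil$ edges is at most
$$\binom{mn}v\binom{4v^2}k(2/n)^k\le\big(C(v/n)^\eta\big)^v .$$
For small $\delta_0$, the sum over $v\le\delta_0n$ tends to zero. So with high probability every connected subgraph in question has $b_1<\eta v+1$. This is at most $2\eta v$ if $v\ge1/\eta$, and forces $b_1\le1$ otherwise. The expected number of cycles of length at most $1/\eta$ is bounded. For large $K$, with probability at least $1/2$ there are at most $K$ of them, for every choice of the omitted indices.
\end{proof}

\subsection{Branching sets}
We write $(y|y')_x=\frac12(d(x,y)+d(x,y')-d(y,y'))$. In $\HH^3$,
\begin{equation}\label{hyp}
(y|y'')_x\ge\min\{(y|y')_x,(y'|y'')_x\}-1 .
\end{equation}
Put $D=C_*\log m$. The absolute constant $C_*$ is chosen large enough for Lemma~\ref{tripod} below, and so that $D\ge10\diam\Delta$. For $A\subset F$, let $N(A)$ be the number of tiles meeting $A$.

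\begin{definition}
Let $A\subset A'\subset F$. We say that $A$ \emph{branches in} $A'$ if, for every lift $x\in\tF$ of a point of $A$, there are lifts $y_1,y_2,y_3$ of points of $A'$ with $d(x,y_i)=1000D$ and $(y_i|y_j)_x\le D$ for $i\ne j$.
\end{definition}

\begin{proposition}\label{grow}
If $m$ is large, there are $\eta,r_0,\delta,\ep_0>0$ such that the following holds for the manifolds of Lemma~\ref{good} with $r\ge r_0$. If each of the nonempty sets $A_0\subset\dots\subset A_j$ branches in the next and $N(A_j)\le\delta n$, then
$$N(A_j)\ge c(1+\ep_0)^jN(A_0).$$
\end{proposition}

\begin{proof}
Choose nested maximal $100D$-separated subsets of the $A_i$. Their sizes lie between $cN(A_i)$ and $N(A_i)$. It suffices to show that two consecutive ones, $S\subset S'$, satisfy $|S'|\ge(1+\ep_0)|S|$. By \eqref{hyp}, each $x\in S$ has three \emph{legs}: geodesics to points of $S'$, of length between $900D$ and $1100D$, whose lifted endpoints have pairwise Gromov products at most $2D$ at $x$. Put $a=|S'|$.

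\emph{Large sets.} Suppose that $a\ge a_0$, a constant to be chosen, and that $|S|\ge0.99a$. We derive a contradiction. Choose a tile containing each point of $S'$. By (L3), each leg is represented by a gallery between the chosen tiles that crosses at most $CD$ side faces, with $C$ absolute. There are at least $m/3\ell$ disjoint intervals of $2\ell+1$ indices. Since $D=o(m)$, one of these intervals is used by the galleries of at most $0.01a$ points. Discard the legs of those points.

Fix an index $i_0$ outside this interval and move each point of $S'$ to the vertex $v_{i_0}$ of its tile. Since $v_i\in\sigma_i$, every remaining leg can be homotoped to a path in $\Gg$ that follows the zigzags of its gallery and avoids the vertex types in the interval. These paths form a subgraph with at most $Ca$ vertices, and each edge is used by the legs of at most $C$ points. Take $\delta\le\delta_0/C$. By Lemma~\ref{good}(1), deleting $2\eta Ca+K$ edges leaves a forest. Discard the legs of all points that use a deleted edge. For $\eta$ small and then $a_0$ large, this affects at most $0.01a$ points.

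Call the points that still have their legs \emph{good}, and the other points of $S'$ \emph{bad}. At most $0.03a$ points are bad. The abstract graph formed by $S'$ and the remaining legs maps to $F$, up to homotopy, through a forest. So each of its components lifts to a finite graph in $\tF$ with $100D$-separated vertices. We show that in each component
\begin{equation}\label{count}
\#\{\text{good points}\}\le8\,\#\{\text{bad points}\},
\end{equation}
which is the desired contradiction.

Fix $o\in\HH^3$. Write $|x|=d(o,x)$ and $(\cdot|\cdot)=(\cdot|\cdot)_o$. For a good $x$, at least two endpoints $y,y'$ of its legs have Gromov product at most $2D+1$ with $o$ at $x$. For these,
$$|y|\ge|x|+800D,\qquad(x|y)\ge|x|-2D-1,\qquad(y|y')\le|x|+2D .$$
Continue outward in the same way from $y$ and $y'$ until bad points $b_x,b_x'$ are reached. By \eqref{hyp} and induction from the end of each chain,
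$$(x|b_x),\,(x|b_x')\ge|x|-3D,\qquad(b_x|b_x')\le|x|+3D .$$
Let $\beta(s)$ be the largest size of a set of bad points with pairwise products at most $s$. Let $S_s$ be the set of good $x$ with $s+4D\le|x|<s+5D$. We claim that
$$\beta(s+8D)\ge\beta(s)+|S_s| .$$
Take a set realizing $\beta(s)$. For each $x\in S_s$, at most one of its elements $b$ has $(b|x)>s+1$. Remove these elements, and add $b_x,b_x'$ for all $x\in S_s$. By \eqref{hyp}, an old and a new element have product at most $s+2$. Distinct points of $S_s$ have product less than $s-2$, so new elements coming from them have product less than $s$. Finally, $(b_x|b_x')\le s+8D$. All these elements are distinct, because a new element has $(b|b)=|b|>s+8D$. This proves the claim, and summing over $s\in D\Z$ gives \eqref{count}.

\emph{Small sets.} If $a<a_0$, it suffices to show that $S\ne S'$. Otherwise every point of $S'$ has three legs. Take $r_0=2200Da_0$. By Lemma~\ref{good}(2), a component of the graph of legs carries a cyclic subgroup, which preserves a geodesic $\gamma\subset\HH^3$. The corresponding lifted graph has finitely many orbits of vertices. Let $x$ be a vertex farthest from $\gamma$, and let $x_0$ be its foot on $\gamma$.

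Suppose $d(x,\gamma)\ge10D$. Then each endpoint $y$ of a leg of $x$ has $(y|x_0)_x\ge5D$, since otherwise it would be farther from $\gamma$ than $x$. If instead $d(x,\gamma)<10D$, two legs follow $\gamma$ in the same direction. In both cases two endpoints have Gromov product greater than $2D$ at $x$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

We fix $m$ and the constants of Proposition~\ref{grow}. We then take $T$ large, $n$ large in terms of $T$, and $F$ as in Lemma~\ref{good} with $r=T^5$. One last parameter $t_1$ will be large in terms of $F$. Constants $c,C$ do not depend on $T$, $n$ or $t_1$.

\subsection{The 3-manifold}
Attach collars $\partial F\times[0,\infty)$ to $F$. Let $t$ be the \emph{height}, equal to $0$ on $F$, and let $\pr$ be the projection to $F$. In Fermi coordinates at $\partial F$ the hyperbolic metric is $ds^2+\cosh^2s\,g_{\partial F}$, $s\le0$. Replace $\cosh s$ by a smooth convex function that equals $1$ for $s\ge0$ and equals $\cosh s$ to the left of a very short interval. This gives a smooth metric $h$ of nonpositive curvature. It is a product on the collars, and on $F$ it is as $C^1$-close to the hyperbolic metric as we wish. In $\tF$ we compute with the hyperbolic metric; our Hessian inequalities there have a fixed margin, so they also hold for $h$.

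Let $f(t)$ be smooth and nondecreasing, with $f=1$ near $0$, $(f^2)'\le2/T$ on $[0,1]$, and
$$f^2=1+t/T\quad\text{on }[1,T^4].$$
For $t\ge T^4$, let $f'/f$ lie in $[T^{-4}/4,T^{-4}]$ and be eventually constant. On $\{t\le t_1\}$ put
$$g=f^{-2}h .$$

For each component $\Sigma$ of $\partial F$, take a handlebody in $\R^3$ with strictly mean convex boundary diffeomorphic to $\Sigma$ \cite{LM}. Scale it so that its boundary area form is smaller than that of $\Sigma$. Add a collar $dr^2+g_r$ along which the area form has positive derivative, and which joins the Euclidean metric smoothly to $f(t_1)^2g$ at $t=t_1$. We call the result a \emph{cap}. It does not depend on $t_1$, since $f'/f$ is eventually constant. Scale the caps by $1/f(t_1)$ and glue them in. This defines $(X,g)$. We prove the theorem for each component of $X$.

Let $Z$ be the support of a nonzero stationary integral 2-varifold in $X$, and put
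$$A_\tau=\pr(Z\cap\{t\le\tau\})\subset F .$$
The slices with $t\ge1$, and those in the collars of the caps, are strictly mean convex toward the handlebodies. Also $\R^3$ contains no compactly supported stationary varifold. So Lemma~\ref{max} shows that $A_1\ne\emptyset$.

Let $\tZ$ be the lift of $Z\cap\{t<t_1\}$ to $\tF$ with its collars. Functions on $\tF$ are extended to the collars by composing with $\pr$. By Lemma~\ref{max} and the formula for a conformal change, at a local maximum of $\psi|_{\tZ}$ there is a plane $P\subset\ker d\psi$ with
\begin{equation}\label{test}
\tr_P\Hess_h\psi\le2(f'/f)\,\partial_t\psi,\qquad\text{where }0\le f'/f\le1/T .
\end{equation}
Our barriers will be given by one formula on $\tF$ and another on each collar, and $\partial_t\psi$ will jump strictly upward across each boundary plane. Such a function lies above a smooth extension of the first formula. So in applying Lemma~\ref{max}, points of boundary planes can be treated as points of $\tF$.

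\begin{lemma}\label{cont}
Let $q\in\tZ$ with $t(q)\le T$, and let $x=\pr q$. Let $o,p\in\HH^3$ and $d(o,x)\le R\le1000D$. Then there is $q'\in\tZ$ with $t(q')\le t(q)+6$ and $d(o,\pr q')=R$, such that $[p,\pr q']$ passes within an absolute distance $C_0$ of $x$. If $t(q)\ge4$, we can take $q'$ in the same collar as $q$.
\end{lemma}

\begin{proof}
Let $a$ be the signed distance to a plane orthogonal to the line from $p$ to $x$, increasing in this direction, with $a(x)=3$. By thinness of triangles, it is enough to find $q'$ with $a(q')\ge1$. Put $\tau=\max\{t(q),2\}$ and
$$\psi=a+\chi(t),\qquad\chi(t)=2\log\cos\frac{t-\tau}2,$$
on the component of $\{|t-\tau|<\pi\}$ containing $q$. If $\tau\ge4$, this component lies in one collar. If it contains $\tF$, then $\chi'(0)\ge\tan1>1$, so the jumps are upward.

The set $K=\tZ\cap\{\psi\ge\psi(q),\ d(o,\pr\cdot)\le R\}$ is compact. On it $a\ge1$, $t\le t(q)+6$ and $|\chi'|\le e^{R+1}$. We have $\Hess a=\tanh a\,(g_{\HH}-da^2)$, both on $\HH^3$ and on any plane. So $\tr_P\Hess\psi\ge\tanh1$ at points of $K\cap\tF$.

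In a collar, a plane $P\subset\ker d\psi$ contains a horizontal unit vector orthogonal to $\nabla a$, and $|dt|_P|^2\le1/(1+\chi'^2)$. Since $\chi''=-(1+\chi'^2)/2$, we get $\tr_P\Hess\psi\ge\tanh1-\frac12$. For large $T$ this is incompatible with \eqref{test}. So $\psi|_K$ attains its maximum at a point $q'$ with $d(o,\pr q')=R$.
\end{proof}

\begin{lemma}\label{tripod}
There is an absolute constant $H$ such that $A_\tau$ branches in $A_{\tau+H}$ for all $\tau\le T/2$.
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Let $x=\pr q$ with $q\in\tZ$ and $t(q)\le\tau$. Let $Y$ be the set of projections, at distance $1000D$ from $x$, of points of $\tZ$ of height at most $\tau+H$. Suppose that no three points of $Y$ have pairwise Gromov products at most $D$ at $x$.

Lemma~\ref{cont} gives $y_+\in Y$, and then, with $p=y_+$, a point $y_-\in Y$ with $(y_+|y_-)_x\le C_0$. So each $y\in Y$ has product greater than $D$ with $y_+$ or with $y_-$. Let $\gamma$ be the geodesic through $y_\pm$. Applying Lemma~\ref{cont} with $p=o=x$, we see that every point of $\tZ$ of height at most $\tau+H-6$ over $B(x,D/2)$ projects within a constant $C_1$ of $\gamma$.

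Call $q'\in\tZ$ \emph{near} if $t(q')\le\tau+H-12$ and $d(x,\pr q')\le D/20$. Apply Lemma~\ref{cont} to a near point, with $o=\pr q'$ and $p=y_\pm$. We find that each point of $\gamma\cap B(x,D/10)$ is within a constant $C_2$ of the projection of a point of $\tZ$ of height at most $t(q')+6$. This point lies in the same collar as $q'$ if $t(q')\ge4$. There are two consequences.
\begin{enumerate}
\item[(i)] All near points of height at least $4$ lie over one boundary plane $\Pi$. Indeed, by (L2), two boundary planes stay within $2C_2$ of each other only on a set of diameter $O(\log m)$, and we take $C_*$ large.
\item[(ii)] Let $q_0$ be a lowest point of $\tZ$ over the closed ball $B(x,C_1+C_2)$, and let $\tau_0\le\tau$ be its height. Then all near points have height at least $\tau_0-6$.
\end{enumerate}

Let $\varrho$ be the distance to $\gamma$, and let $s$ be the arclength coordinate of the foot on $\gamma$, with $s(x)=0$. Put $k_0=\cosh C_1+4$, $k=\tau_0+k_0$ and $H=k_0+12$. Define
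$$U=\cosh\varrho+\begin{cases}(k-t)^2&\text{on the collar of }\Pi,\\ k^2+3k\sinh d(\cdot,\Pi)+Bt+t^2&\text{elsewhere.}\end{cases}$$
If no near point has height at least $4$, use the second formula everywhere and omit the term with $\Pi$. Let $K$ be the set of near points with $t\le k$ and $|s|\le s_1$. Here $s_1$ is a constant chosen below, and we take $D>20(s_1+2C_1)$.

The second formula matters only if some near point has height less than $4$, and then $k<k_0+10$ by (ii). The jump of $\partial_tU$ is upward across $\Pi$ by the choice of $k_0$. It is upward across the other planes for a suitable constant $B$. On $K$, the function $U$ and its gradient are bounded independently of $s_1$.

On $\HH^3$, the Hessian of $\cosh\varrho$ is nonnegative and has two eigenvalues at least $1$. So its restriction to a plane has one eigenvalue at least $1$. Also $\sinh d(\cdot,\Pi)$ is convex on $\tF$, and $\partial_t^2U=2$ in the collars. Hence $\tr_P\Hess U\ge1$ for every plane $P$.

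Put $\psi=U-s^2/s_1^{3/2}$. On $K$, the first two derivatives of the subtracted term are $O(s_1^{-1/2})$. For large $s_1$ and $T$, \eqref{test} shows that $\psi|_K$ attains its maximum where $|s|=s_1$ or $t=k$. In the first case $\psi<0$. In the second the point lies over $\Pi$, so $\psi\le\cosh C_1$. But $\psi(q_0)\ge k_0^2-1$, a contradiction.
\end{proof}

Lemma~\ref{tripod} and Proposition~\ref{grow} force exponential growth of $N(A_\tau)$ as long as it is small. The next lemma shows that the growth is only polynomial.

\begin{lemma}\label{flux}
$N(A_{T/2})\le CT^5N(A_1)$.
\end{lemma}

\begin{proof}
For $x\in\partial F$, let $v(x)$ be the minimum of $T$ and the least height of a point of $Z$ over $x$. This function is lower semicontinuous, and $E=\{v\le1\}\subset A_1$. Write $E_j$ for the closed $j$-neighborhood of $E$ in $\partial F$. For a function $\varphi$ on $\partial F$, put $\omega=\sqrt{1+|\nabla\varphi|^2}$. Suppose a smooth $\varphi$ touches $v$ from below at a point with $1<v<T$. Then \eqref{test}, applied to $\varphi-t$, gives
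\begin{equation}\label{super}
\dv(\nabla\varphi/\omega)\le-\frac1{2T\omega}.
\end{equation}

We regularize by setting $b(x)=\min_y\{v(y)+T^5d(x,y)^2\}$. This function is Lipschitz and semiconcave, and $0\le b\le v$. Let $x\notin E_1$ with $b(x)<T$, and let $y$ be a minimizer. Then $d=d(x,y)\le T^{-2}$ and $1<v(y)<T$.

Suppose $\varphi$ touches $b$ from below at $x$, so that $|\nabla\varphi(x)|=2T^5d$. In the universal cover, let $\iota$ be the translation from $x$ to $y$ along a geodesic through them, and let $\varrho$ be the signed distance to that geodesic. Since $d(x',\iota x')\le d\cosh\varrho(x')$, the function $\varphi-T^5d^2\cosh^2\varrho$ touches $v\circ\iota$ from below at $x$. The subtracted term has zero gradient there, and its Hessian is $d\,|\nabla\varphi|\,d\varrho^2$. So \eqref{super} gives
$$\dv(\nabla\varphi/\omega)\le-\frac1{2T\omega}+T^{-2}.$$
Thus $b$ itself satisfies this inequality almost everywhere on $\{b<T\}\setminus E_1$. By semiconcavity it does so in the sense of distributions: mollify and use Fatou's lemma.

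Test the inequality with $\xi\,(1-b/T)$, where $\xi$ is a 1-Lipschitz cutoff equal to $0$ on $E_1$ and to $1$ outside $E_2$. With $\omega=\sqrt{1+|\nabla b|^2}$, we obtain
$$\int\xi\Big[\frac{|\nabla b|^2}{T\omega}+\Big(1-\frac bT\Big)\Big(\frac1{2T\omega}-\frac1{T^2}\Big)\Big]\le\area(E_2).$$
The bracket is at least $(1-b/T)/(4T)$. Hence
$$\area\{b\le3T/4\}\le17T\area(E_2)\le CT\,N(A_1).$$
This set contains the $\frac12T^{-2}$-neighborhood of $\{v\le T/2\}$. So $\{v\le T/2\}$ meets at most $CT^5N(A_1)$ tiles. Finally, $A_{T/2}\subset A_1\cup\{v\le T/2\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(1)]
Suppose $N(A_{T/2})\le\delta n$. Proposition~\ref{grow} applies to the sets $A_{1+jH}$ with $1+jH\le T/2$. With Lemma~\ref{flux} it gives $(1+\ep_0)^{T/3H}\le CT^5$, which is false for large $T$. So $N(A_{T/2})>\delta n$. On $\{t\le T\}$ we have $f^2\le2$, and the injectivity radius of $h$ is bounded below because $F$ covers a fixed compact orbifold. Lemma~\ref{mono}, applied in $cn$ disjoint balls of fixed radius, shows that the mass is at least $cn$.
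\end{proof}

\subsection{The warped product}
Let $\Theta\subset F$ be the set of points that carry a noncontractible loop of length at most $T^5$. It meets at most $\sqrt n$ tiles. Outside $\pr^{-1}\Theta$, the injectivity radius of $h$, on the manifold with infinite collars, is at least $T^4$.

Let $\zeta\le T^{-4}$ be small in terms of $T$. Choose a smooth function $\mu_1$ with values in $[1,T^2]$ that is independent of $t$ on the collars, equals $T^2$ on $\pr^{-1}\Theta$, and has $|\nabla\log\mu_1|\le\zeta$. We can arrange that $\mu_1=1$ except over $O_T(\sqrt n)$ tiles. Choose a smooth $\mu_2(t)\ge1$ that equals $1$ near $t=0$, is comparable to $(1+\zeta t)^2$, and has $|(\log\mu_2)'|\le\zeta$. On $\{t\le t_1\}$ put $\mu=\mu_1\mu_2$ and $u=\mu f$, so that
$$G=f^{-2}h+\mu^2f^2dz^2 .$$

On a cap, put $u=\mu_2(t_1)f(t_1)\,\bar u$. On a fixed Euclidean ball $\{r\le r_1\}$ in the unscaled cap we take
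$$\bar u=\sqrt{r^2+\sigma^2},\qquad\sigma=\big(n\mu_2(t_1)f(t_1)\big)^{-1}.$$
Elsewhere we extend $\bar u$ so that $u$ is smooth and $\log\bar u$ stays bounded in $C^2$ as $t_1\to\infty$. The circle over the center of this ball has length at most $1$.

\begin{lemma}\label{slab}
Let $q$ be in the support of a stationary integral 2-varifold in $M$. Then, for some $0<\Lambda\le2T^2$, the mass in $\{|z-z(q)|\le\Lambda\}$ is at least $cT^2\Lambda$.
\end{lemma}

\begin{proof}
Let $Z$ be the support, and assume $z(q)=0$. Consider a point of $Z$ at which $h$ has injectivity radius at least $s$, and suppose $|\nabla\log f|,|\nabla\log\mu|\le c/s$ on the $h$-ball of radius $s$. We freeze $f$ and $\mu$ at this point and apply Lemma~\ref{mono}. It gives
\begin{equation}\label{local}
\text{mass at least }cs^2/f^2\text{ within $h$-distance $s$ and $z$-distance }s/(\mu f^2).
\end{equation}
The ratio of this mass to this $z$-distance is $c\mu s$.

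\emph{Case 1: $t(q)\le t_1-1$, and either $\pr q\in\Theta$ or $t(q)\ge T^2$.} If $\pr q\in\Theta$ or $t(q)\ge t_1-T^2$, then $\mu\ge T^2$, and we use \eqref{local} with $s=c$. Otherwise we use it with $s=cT^2$.

\emph{Case 2: $q$ lies over a cap, or $t(q)\ge t_1-1$.} Here constants may depend on everything except $t_1$. Multiply $G$ by $f(t_1)^2$ and put $\theta=\mu_2(t_1)f(t_1)^2z$. The metric becomes the fixed metric of the cap and its adjacent collar, plus $\bar u^2d\theta^2$.

Suppose $q$ lies over $\{r<r_1\}$. There $\Hess\bar u^2=2g_{\R^3}+2r^2d\theta^2$, whose trace on any plane is at least $2$. The quantities $|d\bar u^2|\,|d\theta|$, $\bar u^2|d\theta|^2$ and $\bar u^2|\Hess\theta|$ are at most $2$. So for a small absolute $\lambda>0$, the function $\bar u^2e^{-\lambda\sqrt{1+\theta^2}}$ has Hessian of positive trace on all planes. Its maximum on the lift of $Z$ to $\{r\le r_1\}\times\R$ is at least $\sigma^2e^{-\lambda}$ and is attained at $r=r_1$. At that point $|\theta|\le C\log(1/\sigma)\le Ct_1$.

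So for any $q$ in this case, $Z$ has a point with $|\theta|\le Ct_1$ where the rescaled geometry is bounded. By monotonicity, the $G$-mass is at least $cf(t_1)^{-2}$ within $z$-distance $\Lambda=Ct_1/(\mu_2(t_1)f(t_1)^2)$. The ratio $c\mu_2(t_1)/t_1$ exceeds $T^2$ for large $t_1$.

\emph{Case 3: $t(q)\le T^2$ and $o=\pr q\notin\Theta$.} The $h$-ball of radius $T^3$ about $q$ is embedded, so we work in the universal cover. Rescale $z$ by $\mu(q)\ge1$. Put
$$\psi=a+\chi(t)-\frac{z^2}{40T},\qquad a=\log\cosh d(o,\cdot),\qquad\chi(t)=2t-T\log(1+t/T).$$
We claim that $\psi|_Z$ has no local maximum in this ball with $|z|\le T^2$. We compute with $\mu=1$. The inequalities have a margin depending only on $T$, so they persist for small $\zeta$.

On $\HH^3$ and on any plane, $|da|<1$ and $\Hess a=g_{\HH}-da^2$. Since $\chi'(0)=1$, the jumps are upward. Over $\tF$, a plane $P\subset\ker d\psi$ contains a unit vector orthogonal to $\nabla a$ and $\partial_z$. So there $\tr_P\Hess\psi\ge1-1/(20T)$.

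In a collar, let $\alpha=|da|$, measured on the boundary plane. Use the orthonormal frame $E_1=f\partial_x$, $E_2=f\partial_y$, $E_3=f\partial_t$, $E_4=f^{-1}\partial_z$, where $\partial_x,\partial_y$ are horizontal and $h$-orthonormal, with $\partial_x$ along $\nabla a$. In this frame $d\psi=p=(f\alpha,\,0,\,f\chi',\,-z/(20Tf))$, and $\Hess_G\psi=B+B'$ with
$$B=\operatorname{diag}\Big(f^2(1-\alpha^2),\,f^2,\,f^2\chi'',\,\frac{-1}{20Tf^2}\Big),\qquad
B'=f'\begin{pmatrix}-p_3&0&p_1&0\\0&-p_3&0&0\\p_1&0&p_3&-p_4\\0&0&-p_4&p_3\end{pmatrix}.$$
Let $P_*$ be the plane orthogonal to $p$ and $E_2$. A direct computation gives
$$\tr_{P_*}B'=2f'p_3p_4^2/|p|^2\ge0 .$$
Let $P\subset p^\perp$ be any plane. Write its unit normal in $p^\perp$ as $\cos\vartheta\,E_2+\sin\vartheta\,e$, with $e\in P_*$ a unit vector. Let $P_i$ be the squared length of the projection of $E_i$ to $P$. Then $P_2=\sin^2\vartheta$, and
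$$\tr_PB'=\tr_{P_*}B'+P_2\big(B'(E_2,E_2)-B'(e,e)\big)\ge-3f'|p|P_2\ge-\tfrac12P_2,$$
because $f'\le1/(Tf)$ and $|p|\le3f+T/(20f)$. Since $1/(2Tf^4)\le\chi''\le\frac12$, it follows that
$$\tr_P\Hess_G\psi\ge\frac{(1-\alpha^2)P_1+P_2+P_3}{2Tf^2}-\frac1{20Tf^2}.$$
If $\alpha^2\le\frac12$, the numerator is at least $\frac12$, since $P_1+P_2+P_3\ge1$. If $\alpha^2\ge\frac12$, it is at least
$$P_2+P_3\ge1-p_3^2/|p|^2\ge\alpha^2/(\alpha^2+4)\ge\tfrac19 .$$
So the trace is positive, and the claim follows from Lemma~\ref{max}.

We have $\psi(q)\ge0$. For $s\le T^3/200$, on the set $\{d_h(q,\cdot)\le s,\ |z|=T^2\}$ we have
$$\psi\le2s+2(T^2+s)-T^3/40<0 .$$
By the claim, for every such $s$ there is a point $q_s\in Z$ with $d_h(q,q_s)=s$ and $|z|\le T^2$. At $q_s$ apply \eqref{local} with radius $r_s=c(T+t(q_s))$. The resulting mass is at least $cr_s^2/f^2\ge cTr_s$, and it lies in $\{|z|\le2T^2\}$. By Vitali's lemma, some disjoint family of intervals $[s-r_s,s+r_s]$ has total length at least $cT^3$. So the mass in $\{|z|\le2T^2\}$ is at least $cT^4$.
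\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(2) and (3)]
If the support meets every slice, the intervals given by Lemma~\ref{slab} cover the circle. A disjoint subfamily covers at least a fifth of it. So the mass is at least $cT^2\cdot nT^{-2}=cn$, which proves (2).

On $\{t\le t_1\}$ the volume element of $G$ is $\mu f^{-2}\,d\vol_h\,dz$, and
$$\int_0^\infty\mu_2f^{-2}\,dt\le C\int_0^{T^4}\frac{dt}{1+t/T}+CT\le CT\log T .$$
The volume of $F$ and the area of $\partial F$ are at most $Cn$. For large $n$ this remains true with the weight $\mu_1$, which differs from $1$ over only $O_T(\sqrt n)$ tiles. The volume over the caps is $O(\mu_2(t_1)f(t_1)^{-2})$, which tends to zero as $t_1\to\infty$. Therefore
$$\vol(M)\le nT^{-2}\cdot CnT\log T .$$

It remains to bound the diameter. For any $x\in F$, each of the closed balls $B(x,1000Dj)$ branches in the next. Indeed, from any point of $\tF$ one may take the three required points on a nearest boundary plane, in directions making angles $2\pi/3$. By Proposition~\ref{grow}, every ball of radius $C\log n$ meets more than $\delta n$ of the $4n$ tiles. So every component of $F$ has diameter at most $C\log n$. The collars have $g$-length at most $\int_0^\infty dt/f=O_T(1)$, and the caps are tiny. Each component of $X$ contains a point whose circle has length at most $1$. Hence the corresponding component of $M$ has diameter at most $C\log n$ for large $n$.
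\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} C.~Bordenave, \emph{A new proof of Friedman's second eigenvalue theorem and its extension to random lifts}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{Ca} E.~Cassidy, \emph{Word maps and surface relations in symmetric groups}, arXiv:2608.02210.

\bibitem{FL} M.~Fr\k{a}czyk and B.~Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv:2609.40200.

\bibitem{Fr} M.~Freedman, \emph{$Z_2$-systolic-freedom}, Geom. Topol. Monogr. 2 (1999).

\bibitem{GL} P.~Glynn-Adey and Ye.~Liokumovich, \emph{Width, Ricci curvature, and minimal hypersurfaces}, J. Differential Geom. 105 (2017).

\bibitem{Gr} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).

\bibitem{LaS} M.~Larsen and A.~Shalev, \emph{Characters of symmetric groups: sharp bounds and applications}, Invent. Math. 174 (2008).

\bibitem{LM} H.~B.~Lawson and M.-L.~Michelsohn, \emph{Embedding and surrounding with positive mean curvature}, Invent. Math. 77 (1984).

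\bibitem{LiS} M.~Liebeck and A.~Shalev, \emph{Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks}, J. Algebra 276 (2004).

\bibitem{MP} M.~Magee and D.~Puder, \emph{The asymptotic statistics of random covering surfaces}, Forum Math. Pi 11 (2023).

\bibitem{NR1} A.~Nabutovsky and R.~Rotman, \emph{Volume, diameter and the minimal mass of a stationary 1-cycle}, Geom. Funct. Anal. 14 (2004).

\bibitem{NR2} A.~Nabutovsky and R.~Rotman, \emph{Curvature-free upper bounds for the smallest area of a minimal surface}, Geom. Funct. Anal. 16 (2006).

\bibitem{PR} B.~Petri and J.~Raimbault, \emph{A model for random three-manifolds}, Comment. Math. Helv. 97 (2022).

\bibitem{Pi} J.~Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem{Ra} R.~Rasala, \emph{On the minimal degrees of characters of $S_n$}, J. Algebra 45 (1977).

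\bibitem{Sa} S.~Sabourau, \emph{Volume of minimal hypersurfaces in manifolds with nonnegative Ricci curvature}, J. Reine Angew. Math. 731 (2017).

\bibitem{Si} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Wh} B.~White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010).

\bibitem{WZ} N.~Wu and Z.~Zhu, \emph{An upper bound for the smallest area of a minimal surface in manifolds of dimension four}, arXiv:1702.07034.

\end{thebibliography}

\end{document}
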